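\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainclly}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dw}{\operatorname{Diff}^1_{\omega}(M)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}

\title[Equilibrium states of generic symplectic diffeomorphisms]{Equilibrium states and uniform hyperbolicity for generic symplectic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

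\begin{document}

\begin{abstract}
We prove that a $C^1$-generic symplectic diffeomorphism, in any dimension, has a measure of maximal entropy if and only if it is Anosov. Moreover, if it is not Anosov, then no H\"older potential has an equilibrium state. We also show that topological entropy is locally constant exactly at the Anosov diffeomorphisms, and that in the generic partially hyperbolic case it is strictly smaller than the supremum of the sums of positive Lyapunov exponents of periodic points.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a chaotic system is whether some invariant measure carries all of its complexity. For a homeomorphism $f$ of a compact space and a continuous potential $\varphi$, the \emph{topological pressure} satisfies
$$
P(f,\varphi)=\sup_\mu\Big(h_\mu(f)+\int\varphi\,d\mu\Big),
$$
where $\mu$ runs over the invariant probability measures. A measure attaining the supremum is an \emph{equilibrium state}. For $\varphi=0$ the pressure is the topological entropy $h_{top}(f)$, and equilibrium states are the \emph{measures of maximal entropy}.

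For a transitive Anosov diffeomorphism every H\"older potential has exactly one equilibrium state \cite{Bo}. Existence also holds for all $C^\infty$ diffeomorphisms \cite{N3} and for $C^1$ diffeomorphisms away from homoclinic tangencies \cite{LVY}, but it can fail in finite smoothness \cite{Mi}. In this paper we settle the existence problem for $C^1$-generic symplectic diffeomorphisms.

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2d$, and let $\dw$ be the space of its $C^1$ symplectic diffeomorphisms. We call $f$ \emph{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ in which $E^s$ and $E^u$ are nontrivial and are uniformly contracted and expanded, respectively. It is \emph{Anosov} if one can take $E^c=0$. For a periodic point $p$, let $S(p,f)$ be the sum of its positive Lyapunov exponents, and let $S(f)$ be the supremum of $S(p,f)$ over the hyperbolic periodic points.

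Generic diffeomorphisms that are \emph{not} partially hyperbolic are well understood. Catalan \cite{C} proved that they satisfy $h_{top}(f)=S(f)$, extending \cite{N2,CT,CH}. Buzzi, Crovisier and Fisher \cite{BCF} obtained this formula independently and showed that there is no measure of maximal entropy. Hui \cite{H} excluded equilibrium states of positive entropy in the same setting. These proofs create almost all of the entropy near a single periodic orbit. This is impossible in the partially hyperbolic case, where the strong bundles carry entropy at a definite scale. Our main result covers all cases.

\begin{mainthm}\label{A}
Let $\mathcal F\subset C^0(M,\R)$ be a countable union of compact sets. There is a residual subset of $\dw$ whose non-Anosov elements have no equilibrium state for any $\varphi\in\mathcal F$.
\end{mainthm}

By the Arzel\`a--Ascoli theorem, the set of all H\"older functions is such a family. Symplectic Anosov diffeomorphisms are transitive, so we obtain a complete dichotomy.

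\begin{mainclly}
For $f$ in a residual subset of $\dw$, the following are equivalent:
\begin{enumerate}
\item $f$ is Anosov;
\item $f$ has a measure of maximal entropy;
\item some H\"older potential has an equilibrium state;
\item every H\"older potential has exactly one equilibrium state.
\end{enumerate}
\end{mainclly}

The method also determines where the entropy is stable.

\begin{mainthm}\label{C}
The function $h_{top}$ is constant on a neighborhood of $f\in\dw$ if and only if $f$ is Anosov.
\end{mainthm}

It is asked in \cite{BCF} whether the entropy is locally constant at generic conservative maps whose tail entropy is smaller than their topological entropy. Theorem \ref{C} gives a negative answer, for instance near the product of an Anosov map with the identity. Catalan \cite{C} asked what happens to his formula when there is a nontrivial center bundle. We show that it generically fails.

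\begin{mainthm}\label{D}
For $f$ in a residual subset of $\dw$, one has $h_{top}(f)=S(f)$ if $f$ is not partially hyperbolic, and $h_{top}(f)<S(f)$ if it is.
\end{mainthm}

The proof of Theorem \ref{A} has two main ideas. First, we perturb a horseshoe so that its center dynamics preserves a lattice. We then extract a subset $K$ that is \emph{flat}, in the sense that its center coordinates are locally constant. This costs at most the sum of the positive center exponents in entropy. Snake perturbations over $K$ recover the loss at an arbitrarily small scale, and a further perturbation of size $\delta$ gains entropy proportional to $\delta$.

Second, we repeat this perturbation on disjoint sets, so that its size never adds up. If equilibrium states existed, they would spend half of their time away from the regions already used. Each step would then raise the pressure by a fixed amount, which is absurd.

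The snake is due to Newhouse \cite{N2}, and its versions in several directions at once to \cite{C,BCF}. The linearization of horseshoes follows Avila, Crovisier and Wilkinson \cite{ACW}. Forcing overlaps by means of algebraic units is familiar from Bernoulli convolutions \cite{G}. That step uses the symmetry of symplectic spectra, and we make no claim about volume-preserving or dissipative maps.

In Section 2 we deduce Theorem \ref{A} from Propositions \ref{p.horse} and \ref{p.main}. Section 3 contains the proofs of Theorems \ref{C} and \ref{D}. Proposition \ref{p.horse} is proved in Section 4, and Proposition \ref{p.main} in Sections 5 and 6.

\section{Proof of Theorem \ref{A}}

\subsection{Setting}
All perturbations are symplectic. We embed $M$ in a Euclidean space and write $d_x(f,g)$ for the distance between the $1$-jets of $f$ and $g$ at $x$. Thus $d_{C^1}=\sup_x d_x$.

A \emph{basic set} will mean a hyperbolic set conjugate to an irreducible subshift of finite type. It is locally maximal, and it is either a periodic orbit or a \emph{horseshoe}. We write $\cM(\Lambda)$ for the set of invariant probabilities on $\Lambda$. The letter $\cN$ denotes a weak$^*$ open set of probabilities on $M$. If $\cM(\Lambda)\subset\cN$, the same inclusion holds for every invariant compact set, of a $C^0$-close map, that lies in a small neighborhood of $\Lambda$.

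\begin{theorem}[{\cite[Theorem A]{CH}}]
A generic non-Anosov $f\in\dw$ has, for some $1\le k\le d$, a splitting $E^s\oplus E^c\oplus E^u$ with $\dim E^c=2k$, partially hyperbolic if $k<d$ and trivial if $k=d$. It also has a periodic point $q$ whose eigenvalues along $E^c$ are simple, nonreal and of modulus one.
\end{theorem}

These properties are open. It therefore suffices to work in a small open set $\cU$ on which they hold with the same $k$. We take $\cU$ so small that the derivatives and the angles between the bundles are uniformly controlled. By the strong unstable manifold theorem, we may also fix $r_0>0$ with the following property: for $g\in\cU$, any two distinct points of a strong unstable leaf have iterates, at some time in $\Z$, more than $2r_0$ apart.

\subsection{Pressure at a fixed scale}
Fix $f$ and $\varphi$, and let $\varphi_n$ be the $n$-th Birkhoff sum. An \emph{$(n,r)$-net} of $X\subset M$ is a finite family of pairs $(y,s)\in M^n\times\R$ such that every $x\in X$ satisfies, for one of the pairs,
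$$
d(f^ix,y_i)<r\quad(0\le i<n),\qquad \varphi_n(x)<s .
$$
Its \emph{weight} is $\sum e^s$. Nets can be concatenated, and their weights then multiply. A net of a compact set remains a net of a neighborhood of that set, for all maps $C^0$-close to $f$.

For $K$ compact and invariant, let $W_n$ be the infimum of the weights of $(n,r)$-nets of $K$. Put
$$
P(f|K,\varphi,r)=\lim_n\tfrac1n\log W_n=\inf_n\tfrac1n\log W_n .
$$
We omit $K$ when $K=M$. The function $P(f,\varphi,r)$ is upper semicontinuous in $f$ for the $C^0$ topology and $1$-Lipschitz in $\varphi$.

We have $W_n\ge\sum_{x\in E}e^{\varphi_n(x)}$ for every $(n,2r)$-separated set $E\subset K$. The reverse inequality holds for some $(n,r)$-separated set: choose successively an uncovered point that maximizes $\varphi_n$. Hence $P(f|K,\varphi,r)$ increases to $P(f|K,\varphi)$ as $r\to0$.

\begin{lemma}\label{l.count}
Let $b\in\R$, $c,\eps>0$ and $C\ge1$. Suppose that $M$ has an $(l,r)$-net of weight at most $Ce^{lb}$ for every $l\ge0$. Suppose that sets $V_0,\dots,V_{j-1}$ have $(L_i,r)$-nets of weight at most $e^{L_i(b-c)}$, where
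\begin{equation}\label{e.L}
Ce^{-\eps L_i}\le 2^{-i-1}(1-e^{-\eps}).
\end{equation}
Then, for $0<t<1$, the set of points having at least $tn$ of their first $n$ iterates in $\bigcup V_i$ has an $(n,r)$-net of weight $O(e^{n(b+\eps-tc)})$.
\end{lemma}

\begin{proof}
Read the orbit of such a point from time $0$. When it is in some $V_i$ and at least $L_i$ steps remain, mark a block of length $L_i$ and skip to its end. Otherwise advance one step. The blocks have total length at least $tn-\max L_i$.

By concatenation, the points with a given pattern of $m$ blocks have a net of weight $O(C^me^{n(b-tc)})$. Let $a_n$ be the sum of $C^m$ over all patterns. Then $a_n= a_{n-1}+C\sum_i a_{n-L_i}$, with $a_0=1$ and $a_n=0$ for $n<0$. By \eqref{e.L} and induction, $a_n\le e^{\eps n}$.
\end{proof}

\subsection{Two propositions}
We postpone the proofs of the next two results. The first is an auxiliary statement in the spirit of \cite{K,Ge} and \cite[Theorem 6]{BCF}. We need it for measures with zero exponents as well.

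\begin{proposition}\label{p.horse}
There is a residual set $\cR\subset\dw$ with the following property. Let $f\in\cR$, let $\mu\in\cN$ be ergodic, let $\eta>0$, and let $O\subset M$ be open and nonempty. Then $f$ has a horseshoe $\Lambda$ that meets $O$ and satisfies $\cM(\Lambda)\subset\cN$ and $h_{top}(f|\Lambda)>h_\mu(f)-\eta$.
\end{proposition}

Let $H(f,\varphi)$ be the supremum of $P(f|\Lambda,\varphi)$ over the basic sets of $f$. It is lower semicontinuous in $f$ and $1$-Lipschitz in $\varphi$. It equals $P(f,\varphi)$ for $f\in\cR$.

\begin{proposition}\label{p.main}
There is $\kappa>0$, depending only on $\cU$, with the following property. Let $f\in\cR\cap\cU$, let $\mu\in\cN$ be ergodic, let $Z\subset M$ be compact, and let $0<\eta<\delta$ be small. Then there are $f'$ with $d_{C^1}(f',f)<\eta$ and a basic set $K$ of $f'$ such that:
\begin{enumerate}
\item[(a)] $P(f'|K,\varphi)=P(f'|K,\varphi,r_0)$ for every continuous $\varphi$.
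\item[(b)] All periodic orbits of $K$ have the same exponents. If $\lambda^c$ and $\lambda^u$ are the sums of the positive ones along $E^c$ and $E^u$, then $h_{top}(f'|K)+\lambda^c$ and $\lambda^u+\lambda^c$ both exceed $h_\mu(f)-\eta$.
\item[(c)] For every open $V\supset K$ there is $g$, arbitrarily $C^0$-close to $f'$ and equal to $f'$ outside $V$, with
$$
d_{C^1}(g,f')<\delta,\qquad d_x(g,f')<\eta\quad\text{for }x\in Z,
$$
that has a horseshoe $\Lambda_g\subset V$ satisfying $\cM(\Lambda_g)\subset\cN$ and
$$
h_{top}(g|\Lambda_g)>h_\mu(f)+\kappa\delta\,(1-\mu(Z))-\eta .
$$
\end{enumerate}
Given finitely many distinct ergodic measures, one $f'$ can be chosen for all of them, with pairwise disjoint sets $K$.
\end{proposition}

\subsection{Proof of Theorem \ref{A}}
It is enough to treat one compact set $\Phi$ of potentials.

\begin{lemma}\label{l.gap}
The set of $f\in\cU$ such that $H(f,\varphi)>P(f,\varphi,r_0)$ for all $\varphi\in\Phi$ is open and dense.
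\end{lemma}

\begin{proof}
Openness follows from semicontinuity and the compactness of $\Phi$. For density, take $f\in\cR\cap\cU$ and a small $\delta>0$, and put $\eps=\kappa\delta/10$. Choose a finite $\eps$-dense set $\{\varphi^i\}\subset\Phi$, and ergodic measures $\mu_i$ with $h_{\mu_i}(f)+\int\varphi^id\mu_i>P(f,\varphi^i)-\eps$.

Apply Proposition \ref{p.main} to the distinct measures among the $\mu_i$, with $Z=\emptyset$, with small $\eta$ and $\cN$, and with disjoint sets $V$. We get $g$ with $d_{C^1}(g,f)<2\delta$ and $H(g,\varphi^i)>P(f,\varphi^i)+7\eps$. As $g$ can be taken arbitrarily $C^0$-close to $f$, we also have $P(g,\varphi^i,r_0)<P(f,\varphi^i)+\eps$. The required inequality follows for all $\varphi\in\Phi$.
\end{proof}

For an ergodic $\mu$, let $h(\mu,r)$ be the upper exponential growth rate of the least number of $(n,r)$-Bowen balls whose union has measure at least $1/2$. By Katok's formula \cite{K}, $h(\mu,r)\to h_\mu(f)$ as $r\to0$. Let $\cE(\eps,r)$ be the set of $f\in\cR\cap\cU$ such that
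\begin{itemize}
\item $P(f,\varphi)\ge P(f,\varphi,r_0)+40\eps$ for all $\varphi\in\Phi$;
\item some $\varphi\in\Phi$ has an ergodic equilibrium state $\mu$ with $h(\mu,2r)>h_\mu(f)-\eps$.
\end{itemize}
Almost every ergodic component of an equilibrium state is an equilibrium state. So, by Lemma \ref{l.gap}, a generic $f\in\cU$ having an equilibrium state for some $\varphi\in\Phi$ belongs to $\cE(\eps,r)$ for some positive rationals $\eps,r$. The theorem therefore follows from the next claim.

\medskip
\noindent\emph{Claim: each set $\cE=\cE(\eps,r)$ is nowhere dense.}
\medskip

Suppose that $\cE$ is dense in some open set, and take $f_0\in\cE$ in that set. Write $p(\varphi)=P(f_0,\varphi)$. By semicontinuity and compactness, there are $\delta>0$ and $C\ge1$ such that $\cE$ is dense in the ball $\mathcal B\subset\cU$ of radius $2\delta$ around $f_0$, and the following holds for all $g\in\mathcal B$ and $\varphi\in\Phi$:
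\begin{gather}
P(g,\varphi,r_0)<p(\varphi)-39\eps,\qquad P(g,\varphi)>p(\varphi)-\eps,\label{e.ball}\\
M\text{ has an $(l,r)$-net of weight at most }Ce^{l(p(\varphi)+\eps)}\text{ for every }l.\label{e.net}
\end{gather}

We construct maps $f_j\in\cE\cap\mathcal B$, compact sets $V_j$, and integers $L_j$ satisfying \eqref{e.L}. Let $\varphi^j$ and $\mu_j$ be the potential and the measure associated with $f_j\in\cE$, and put $Z_j=V_0\cup\dots\cup V_{j-1}$. We require, for all $i<j$:
\begin{enumerate}
\item[(I)] for $f_j$ and every $\varphi\in\Phi$, the set $V_i$ has an $(L_i,r)$-net of weight at most $e^{L_i(p(\varphi)-38\eps)}$;
\item[(II)] $P(f_j,\varphi^i)>P(f_i,\varphi^i)+\kappa\delta/3$.
\end{enumerate}

Suppose that $f_j$ has been constructed. We first show that $\mu_j(Z_j)<1/2$. Assume the contrary, and apply Lemma \ref{l.count} with $b=p(\varphi^j)+\eps$, $c=39\eps$ and $t=1/3$. By Birkhoff's theorem, a set of $\mu_j$-measure tending to one has an $(n,r)$-net of weight $O(e^{n(p(\varphi^j)-11\eps)})$. We may assume that on this set the $n$-th Birkhoff sum is $n\int\varphi^jd\mu_j+o(n)$. Counting the pairs of the net that are used gives
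$$
h(\mu_j,2r)+\int\varphi^jd\mu_j\le p(\varphi^j)-11\eps .
$$
But the left side exceeds $P(f_j,\varphi^j)-\eps>p(\varphi^j)-2\eps$, a contradiction.

Now apply Proposition \ref{p.main} to $f_j$, $\mu_j$ and $Z_j$, with very small $\eta$ and $\cN$. We get $f_j'$ and $K_j$. By (a) and \eqref{e.ball},
$$
P(f_j'|K_j,\varphi)<p(\varphi)-39\eps\qquad\text{for all }\varphi\in\Phi .
$$
Using a finite $\eps/4$-dense subset of $\Phi$, we find $L_j$ satisfying \eqref{e.L} and a compact neighborhood $V_j$ of $K_j$ for which the nets required in (I) exist for every map $C^0$-close to $f_j'$.

By (c), there is such a map $g_j$ that equals $f'_j$ outside $V_j$ and has a horseshoe in the interior of $V_j$. Since $\mu_j(Z_j)<1/2$ and $\mu_j$ is an equilibrium state, the pressure of $\varphi^j$ on this horseshoe exceeds $P(f_j,\varphi^j)+\kappa\delta/3$. Choose $f_{j+1}\in\cE$ very close to $g_j$.

The change from $f_j$ to $f_{j+1}$ is arbitrarily small in the $C^0$ topology. Its effect on the $1$-jet is arbitrarily small outside $V_j\setminus Z_j$, and at most $\delta$ plus an arbitrarily small error on $V_j\setminus Z_j$. We take these errors summable, and small compared with the robustness of the nets and horseshoes of all earlier steps. Then (I) persists. So does (II), because the $i$-th horseshoe lies in the interior of $V_i$, and $V_i\subset Z_j$ for $j>i$. The sets $V_j\setminus Z_j$ are pairwise disjoint, so all the maps constructed stay in $\mathcal B$. The induction is complete.

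Finally, pass to a subsequence along which the $\varphi^j$ are mutually $\kappa\delta/6$-close. By (II), $P(f_j,\varphi^j)$ increases by at least $\kappa\delta/6$ at each term. This is impossible, since the derivatives and the potentials are bounded. \qed

\section{Entropy and Lyapunov exponents: proofs of Theorems \ref{C} and \ref{D}}

\begin{proof}[Proof of Theorem \ref{C}]
Anosov diffeomorphisms are structurally stable. If $f$ is not Anosov, Newhouse \cite{N1} showed that it is approximated by maps with a quasi-elliptic periodic point, which is a persistent obstruction to being Anosov. So every neighborhood of $f$ contains a set $\cU$ as in Section 2. Take $f_0\in\cR\cap\cU$ and an ergodic measure of almost maximal entropy. Proposition \ref{p.main} with $Z=\emptyset$ gives $g\in\cU$ with $h_{top}(g)>h_{top}(f_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By \cite{C}, generically $h_{top}\le S$, with equality in the absence of partial hyperbolicity. The function $S$ is lower semicontinuous, hence continuous at generic points. Let $\mathcal D$ be the set of continuity points of $S$ in $\cR$ at which $h_{top}=S$. We must show that $\mathcal D$ is not dense in any open set of partially hyperbolic maps.

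We use the following consequence of the symplectic Franks lemma \cite[Lemma 2.3]{C}. Choose a proportion $\tau$ of the points of a hyperbolic periodic orbit. At these points, compose the derivative with a symplectic map that multiplies the Lagrangian unstable space by $e^{\kappa'\delta}$, where $\kappa'>0$ is a uniform constant. This is a $\delta$-perturbation with arbitrarily small support. It keeps the orbit hyperbolic and raises $S(p,\cdot)$ by at least $\kappa'\delta\tau$. This already settles the Anosov case, where $h_{top}$ is locally constant.

Suppose then that $\mathcal D$ is dense in a ball of radius $2\delta$, centered at $f_0\in\mathcal D$ and contained in a set $\cU$ with $k<d$. Let $\chi>0$ be a uniform lower bound for the exponents along $E^u$, and put $\eps=\chi/8$. Consider nets for $\varphi=0$ at scale $r_0$. Fix $b>\eps$ such that $M$ always has $(l,r_0)$-nets of weight at most $e^{lb}$. Fix $t<1$ with $b+\eps-t(b-\eps)<\chi/2$.

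We construct $f_j\in\mathcal D$ inductively. The earlier steps provide compact neighborhoods $V_0,\dots,V_{j-1}$ of periodic orbits. They have $(L_i,r_0)$-nets of weight at most $e^{\eps L_i}$, where \eqref{e.L} holds with $C=1$. The earlier Franks perturbations are supported in a compact subset $Y_j$ of the interior of $Z_j=\bigcup_{i<j}V_i$.

Apply Proposition \ref{p.main} to $f_j$ and a measure with entropy close to $S(f_j)$. By (b) and the continuity of $S$ at $f_j$, the number $\lambda^u+\lambda^c$ is arbitrarily close to $S(f_j)$, and $h_{top}(f'|K)>\chi/2$. By (a) and Lemma \ref{l.count}, $K$ contains arbitrarily long orbit segments that spend a proportion less than $t$ of their time in $Z_j$. So some invariant measure on $K$ gives mass at most $t$ to the interior of $Z_j$. Periodic measures are dense in $\cM(K)$. Hence some periodic orbit of $K$ has a proportion at least $(1-t)/2$ of its points outside $Y_j$.

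Choose $L_j$ and a small neighborhood $V_j$ of this orbit. Perform the Franks perturbation at those points, inside $V_j\setminus Y_j$, and take $f_{j+1}\in\mathcal D$ very close to the result. Then $S(f_{j+1})>S(f_j)+\kappa'\delta(1-t)/3$. As in Section 2, the nets persist. The perturbations of size $\delta$ have disjoint supports, so the maps stay in the ball. This contradicts the boundedness of $S$.
\end{proof}

\section{Closing many orbits at once: proof of Proposition \ref{p.horse}}

We use Pugh's lemma in the following form; see \cite{PR} and \cite[Appendix A]{BC}. For a cube $\Delta$ in a chart, $t\Delta$ is the concentric cube dilated by $t$.

\begin{lemma}\label{l.pugh}
Let $p$ be a nonperiodic point of $f$ and let $\alpha,\tau>0$. There are $N\ge1$ and a smooth chart at $p$ with the following property. For every cube $\Delta$ in a small neighborhood of $p$ and all $a,b\in\Delta$, there are points $b=z_0,\dots,z_N=a$ in $(1+\alpha)\Delta$ such that
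$$
d(f^jz_j,f^jz_{j+1})\le\tau\rho_j\qquad(0\le j<N),
$$
where $\rho_j$ is the distance from $f^j((1+\alpha)\Delta)$ to the complement of $f^j((1+2\alpha)\Delta)$.
\end{lemma}

We also use elementary perturbations. In a Darboux chart, take a translation of size $\tau\rho$, or a linear symplectic map $\tau$-close to the identity. Cutting off its Hamiltonian realizes it near the center of a ball of radius $\rho$, by a map supported in that ball. This map is $O(\tau)$-close to the identity in $C^1$ and has $C^2$ norm $O(1/\rho)$.

\begin{lemma}\label{l.close}
Let $f$ be a $C^\infty$ symplectic diffeomorphism, let $\mu\in\cN$ be ergodic with entropy $h>0$, and let $\eta>0$. Then $f$ is a $C^1$ limit of maps $g$ having a basic set $\Lambda$ with $\cM(\Lambda)\subset\cN$ and $h_{top}(g|\Lambda)>h-\eta$.
\end{lemma}

\begin{proof}
Fix small $\eps,\tau>0$. The letter $C$ denotes constants that depend only on $f$. Terms $o(n)$ may depend on all the fixed choices.

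\smallskip
\emph{Step 1: typical points.} Let $E^-\oplus E^0\oplus E^+$ be the Oseledets splitting according to the sign of the exponents. There are $\rho>0$, $C_0>0$ and a compact set $G$ of positive measure, on which the splitting is continuous, such that uniformly for $x\in G$, as $n\to\infty$:
\begin{enumerate}
\item Between any two times in $[0,n]$, the forward derivatives on $E^-\oplus E^0$ and the backward derivatives on $E^0\oplus E^+$ have norm at most $e^{o(n)}$. So do the projections of the splitting. The norms of $Df^n|E^-(x)$ and $Df^{-n}|E^+(f^nx)$ tend to zero.
\item The empirical measures of $x$ converge to $\mu$, and the projections have norm at most $C_0$ at half of the first $n$ iterates or more.
\item The $(n,\rho)$-Bowen ball of $x$ has measure at most $e^{-n(h-\eps)}$.
\item $d(f^ix,f^jx)\ge e^{-o(n)}$ for $0\le i<j\le n$.
\end{enumerate}
Items (1)--(3) follow from the theorems of Oseledets, Birkhoff, Brin--Katok \cite{BK} and Egorov.

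For (4), recall that since $h>0$, the first return time of a typical point to its Bowen ball of length $l$ and small radius grows exponentially in $l$ \cite{DW}. So there are $c>0$ and a set of positive measure on which $d(f^ly,y)\ge c\,l^{-1/c}$ for all $l\ge1$. Up to time $n$, the gaps between visits of a typical orbit to this set are $o(n)$. Iterating the pair $f^ix,f^jx$ until the next visit of its first point gives (4).

\smallskip
\emph{Step 2: selecting returns.} This step adapts Ma\~n\'e's argument \cite{Ma}. Choose a nonperiodic $\mu$-density point $p$ of $G$ with $\mu(B(p,s))\ge s^{2d+1}$ for small $s$. Choose $\alpha$ with $(1+2\alpha)^{2^{2d}}\le3/2$, and apply Lemma \ref{l.pugh}. The polynomial lower bound gives a doubling inequality along a sequence of radii tending to zero. So there are arbitrarily small cubes $Q$ centered at $p$ with $\mu(5Q\setminus G)\le\mu(Q)/4$.

Let $X_0$ be a finite set with two points in $Q$. We claim that some cube $\Delta$ contains two points of $X_0$, satisfies $(1+2\alpha)\Delta\subset5Q$, and has no point of $X_0$ in $(1+2\alpha)\Delta\setminus\Delta$. Indeed, consider the first $2^{2d}$ annuli between consecutive cubes $(1+2\alpha)^jQ$. If one of them misses $X_0$, we are done. Otherwise $\frac32Q$ contains more than $2^{2d}$ points, so one of its half-size subcubes $Q'$ contains two. We have $5Q'\subset5Q$, and $Q'$ is smaller than $Q$ by the factor $3/4$. We repeat with $Q'$. The process stops because $X_0$ is finite.

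Apply this to the orbit of $z\in Q$ up to its first return to $Q$, and select two consecutive visits $x$ and $f^nx$ to $\Delta$. The maps $z\mapsto x$ and $z\mapsto f^nx$ are injective and piecewise powers of $f$, so they preserve measure. Hence the selected points $x$ with $x,f^nx\in G$ have measure at least $\mu(Q)/2$.

For some $n$, those with return time $n$ form a set $G_n$ of measure at least $\mu(Q)/(4n^2)$. Each $x\in G_n$ has a cube $\Delta_x$ with
\begin{equation}\label{e.cube}
x,f^nx\in\Delta_x,\qquad f^ix\notin(1+2\alpha)\Delta_x\quad(0<i<n).
\end{equation}
As $Q$ shrinks, $n\to\infty$. By (4), the sizes of $\Delta_x$ and $Q$ are at least $e^{-o(n)}$. Thus $\mu(G_n)\ge e^{-o(n)}$. By (3), $G_n$ contains an $(n,\rho)$-separated set with at least $e^{n(h-\eps)-o(n)}$ points.

For $x\in G$ near $p$, choose continuous symplectic frames $u(x):\R^{2d}\to T_xM$ that send a fixed decomposition $\R^-\oplus\R^0\oplus\R^+$ to the Oseledets splitting. Let $H_x$ be the $\R^0$-block of $u(f^nx)^{-1}Df^n(x)u(x)$. Put $\beta=C'\eps$, where the large constant $C'$ depends only on $f$ and is fixed in Step 4. By the pigeonhole principle, the separated set has a subset $X$ with
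$$
\#X\ge e^{n(h-2\eps-C\beta)}
$$
on which the data $x,\ f^nx,\ u(x),\ u(f^nx),\ H_x,\ \Delta_x$ vary by less than $e^{-\beta n}$. Fix $a\in X$ and put $b=f^na$.

\smallskip
\emph{Step 3: the perturbation.} Apply Lemma \ref{l.pugh} to $a,b\in\Delta_a$. Compose $f$ with elementary translations in the balls $B(f^jz_j,\rho_j/2)$. We get $g_0$ with $g_0^N(b)=f^Na$. By \eqref{e.cube}, the points $f^ix$ with $x\in X$ and $N\le i<n$ are at distance at least $e^{-o(n)}$ from these balls. So $o_i=g_0^i(b)$ is a periodic orbit of period $n$, and $o_i=f^ia$ for $N\le i<n$.

Put $m=\lfloor\eps n\rfloor$. We compose $g_0$ with elementary perturbations in the balls $B(o_i,e^{-\eps n})$, $N\le i<m$, that fix $o_i$ and have derivative $B_i$ there. For $x\in X$ and $i\le m$ we have $d(f^ix,f^ia)\le e^{(C\eps-\beta)n}$. So, by (4), these balls are disjoint from each other, from the earlier balls, and from the points $f^ix$ with $m\le i<n$. Call the resulting map $g$. Its $C^2$ norm is at most $e^{C\eps n}$.

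Define $B_N$ by
$$
B_N\,Dg_0^N(b)\,u(b)=Df^N(a)\,u(a)\,(\Id\oplus R\oplus\Id),
$$
where $R$ is a symplectic map of $\R^0$ to be chosen. Then $B_N$ is $\tau$-close to the identity provided $Q$ is small and $R$ lies in a neighborhood of $\Id$ that does not depend on $n$.

Fix a Lagrangian subspace $L\subset\R^0$. At the times $N<i<m$ at which the projections are bounded by $C_0$, let $B_i$ be the identity on $E^\pm$. On $E^0$, let it multiply $Df^i(a)u(a)L$ by $e^{\tau'}$, and a uniformly transverse Lagrangian complement by $e^{-\tau'}$. Here $\tau'>0$ depends on $\tau$ and $C_0$, and is so small that $B_i$ is $\tau$-close to the identity. At the other times let $B_i=\Id$. Thus $d_{C^1}(g,f)=O(\tau)$.

In the frame $u(b)$, the map $Dg^n(b)$ is block diagonal. Its $\R^0$-block is $HR$, where $H$ does not depend on $R$. By (1) and (2), $H$ expands every vector of $L$ by at least $e^{\tau'm/3-o(n)}$. So $H=U\diag(\Sigma,\Sigma^{-1})U'$, where $U,U'$ are unitary and the entries of the diagonal matrix $\Sigma$ tend to infinity with $n$.

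By compactness of the unitary group, we can choose a unitary $R$ in the allowed neighborhood so that the upper left block of $U'RU$ has inverse bounded independently of $n$. By the cone criterion, $HR$ is then hyperbolic for large $n$. It contracts and expands by a factor at least $2$, and the angle between its stable and unstable spaces is bounded below. If $E^0=0$, this choice is unnecessary.

\smallskip
\emph{Step 4: shadowing.} To $x\in X$ associate the block
$$
o_0,\dots,o_{m-1},\,f^mx,\dots,f^{n-1}x .
$$
Any bi-infinite concatenation of blocks is a pseudo-orbit $(y_i)$ of $g$, with jumps at most $e^{(C\eps-\beta)n}$. Define $A_i:T_{y_i}M\to T_{y_{i+1}}M$ to be $Dg(y_i)$, followed at the two jumps of the block of $x$ by
$$
Df^m(x)\,u(x)\,u(a)^{-1}Df^m(a)^{-1}\quad\text{and}\quad u(b)\,(\Id\oplus H_aH_x^{-1}\oplus\Id)\,u(f^nx)^{-1},
$$
respectively. In charts these two maps are $e^{(C\eps-\beta)n}$-close to the identity.

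In the frame $u(b)$, the product of the $A_i$ over the block of $x$ is block diagonal. Its $\R^\pm$-blocks are those of $u(f^nx)^{-1}Df^n(x)u(x)$, and its $\R^0$-block is exactly $HR$. Use (1) after time $m$ and the trivial bound before it. We find that $(A_i)$ has an invariant stable and unstable splitting with projections bounded by $e^{C\eps n}$, on which $l$ forward, respectively backward, steps have norm at most $e^{C\eps n}2^{-l/n}$.

Consequently the operator $(v_i)\mapsto(v_{i+1}-A_iv_i)$ on bounded sequences has an inverse of norm at most $e^{C\eps n}$. Take $C'$ large compared with these constants $C$. The contraction principle gives a unique $g$-orbit within $e^{-\beta n/2}$ of $(y_i)$. Along this orbit the corresponding operator for $Dg$ is invertible, with a uniform bound. So these orbits form a compact hyperbolic set $\Lambda$.

The orbit determines its sequence of blocks. Indeed, $o_N$ is $e^{-o(n)}$-far from the other points of the blocks, and distinct points of $X$ are $\rho$-separated at some time in $[m,n)$. Thus $\Lambda$ is a basic set with entropy $\frac1n\log\#X$. By (2), $\cM(\Lambda)\subset\cN$ for small $Q$. As $\eps$ and $\tau$ are arbitrary, the lemma follows.
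\end{proof}

\begin{proof}[Proof of Proposition \ref{p.horse}]
Let $\cR$ be a residual set of maps $f$ with the following properties.
\begin{itemize}
\item $P(\cdot,\varphi,1/m)$ is continuous at $f$, for all $m$ and all $\varphi$ in a countable dense set. Consequently $\liminf_{g\to f}P(g,\varphi)\ge P(f,\varphi)$ for all $\varphi$.
\item For $\cN$ in a countable basis and $t$ rational, $f$ is not on the boundary of the open set of maps having a basic set $\Lambda$ with $\cM(\Lambda)\subset\cN$ and entropy greater than $t$.
\item The homoclinic class of each hyperbolic periodic orbit is $M$ \cite{ArBC}.
\item Every ergodic measure is a limit of periodic measures \cite[Theorem 2.5]{C}.
\end{itemize}

We first find a basic set with the required measures and entropy. By the second property, it suffices to find one for maps arbitrarily close to $f$. If $h_\mu(f)=0$, approximate $\mu$ by a periodic measure. If that orbit is not hyperbolic, a small perturbation creates a hyperbolic periodic orbit near it, as in the proof of \cite[Lemma 2.6]{C}.

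Suppose that $h_\mu(f)>0$, and take smooth symplectic maps $g_n\to f$ \cite{Z}. Let $\mathcal K$ be the compact set of subsequential limits of pairs $(\nu_n,h_{\nu_n}(g_n))$, with $\nu_n$ ergodic for $g_n$. By the first property, for every $\varphi$ some $(\nu,t)\in\mathcal K$ satisfies
$$
t+\int\varphi\,d\nu\ge h_\mu(f)+\int\varphi\,d\mu .
$$
By the Hahn--Banach theorem, the closed convex hull of $\mathcal K$ contains a pair $(\mu,t)$ with $t\ge h_\mu(f)$. This pair is the barycenter of a probability on $\mathcal K$. Since $\mu$ is ergodic, that probability is carried by pairs with first coordinate $\mu$. Hence, along a subsequence, there are ergodic $\nu_n\to\mu$ with $\lim h_{\nu_n}(g_n)\ge h_\mu(f)$. Lemma \ref{l.close} applied to $(g_n,\nu_n)$ gives the desired basic sets.

Finally, let $\Lambda$ be such a basic set of $f$. One of its periodic orbits has a transverse homoclinic point $z\in O$. The union of $\Lambda$ and the orbit of $z$ is hyperbolic, and all its invariant measures are supported on $\Lambda$. By shadowing, it lies in a horseshoe contained in an arbitrarily small neighborhood of it. This horseshoe has the required properties.
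\end{proof}

\section{Flat hyperbolic sets}

In this section all maps lie in $\cU$. Call a horseshoe \emph{diagonal} if it is covered by finitely many disjoint Darboux charts, and by finitely many disjoint open \emph{pieces}, such that each piece lies in one chart and is sent into one chart by an affine map with diagonal linear part. We also require that the coordinate lines form a dominated splitting over the horseshoe. We write the coordinates as $(\xi,c)$, where $c\in\R^{2k}$ corresponds to $E^c$ and $\xi$ to $E^s\oplus E^u$.

The next lemma is a variant of \cite[Theorem B]{ACW}. We give a proof because we need the charts to be symplectic.

\begin{lemma}\label{l.lin}
Let $\Lambda$ be a horseshoe of a $C^2$ map $f$ that meets an open set $O$, and let $\eta>0$. An arbitrarily $C^1$-small perturbation, supported arbitrarily near $\Lambda$, has a diagonal horseshoe near $\Lambda$ that meets $O$ and has entropy greater than $h_{top}(f|\Lambda)-\eta$. The moduli of the diagonal entries lie in a discrete multiplicative group. The charts are arbitrarily small, and on each of them the Riemannian metric is constant up to a factor arbitrarily close to $1$.
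\end{lemma}

\begin{proof}
By the diagonalization theorem \cite[Theorem 3.2]{ACW}, a $C^2$-small symplectic perturbation supported near $\Lambda$ has a horseshoe that is Hausdorff-close to $\Lambda$, loses arbitrarily little entropy, and has a dominated splitting into lines. So we may assume that $\Lambda$ has such a splitting, and we let $h$ be its entropy.

Cover $\Lambda$ by disjoint Darboux charts. The splitting is $\theta$-H\"older for some $0<\theta\le1$. Hence there are $\theta$-H\"older symplectic frames $u(x)$ on $\Lambda$ such that $J(x)=u(fx)^{-1}Df(x)u(x)$ is diagonal.

For small $\rho$, put $\gamma=\rho^{\theta/4}$ and consider two cubical grids, of sides $\rho$ and $\rho^2$. The \emph{margin} of a grid of side $s$ is the $\gamma s$-neighborhood of its walls. Translate the grids so that the doubled margins have mass $O(\gamma)$ for the measure of maximal entropy of $\Lambda$. Code $\Lambda$ by a subshift of finite type. Centered cylinders of some length $L=O(|\log\rho|)$ have diameter less than $\gamma\rho^2$. Forbid those that meet a margin. Their total mass is $O(\gamma)$.

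Take $n$ of order $L^2$, a multiple of the period of the subshift. The number of periodic points of period $n$ is comparable to $e^{hn}$. The proportion of them containing a forbidden word is $O(n\gamma)$, which tends to zero with $\rho$. The proportion whose orbit misses $O$ also tends to zero. Among the remaining ones, at least $e^{hn-O(L)}$ have the same first $L$ symbols. Their words can be concatenated freely without creating a forbidden word. So there is a subhorseshoe $\Lambda'$ that avoids the margins, meets $O$, and has entropy $h-o(1)$.

For each large cube $Q$ meeting $\Lambda'$, let $u_Q$ be the frame at one of its points in $\Lambda'$. A small cube containing a point $x\in\Lambda'$ lies in one large cube $Q$ and is sent into one large cube $Q'$. On it consider
$$
F(z)=f(x)+u_{Q'}\,\tilde J\,u_Q^{-1}(z-x),
$$
where the diagonal symplectic matrix $\tilde J$ is obtained from $J(x)$ by rounding the logarithms of the moduli of its entries to $\rho^\theta\Z$. The map $F^{-1}\circ f$ fixes $x$ and is $O(\rho^\theta)$-close to the identity in $C^1$.

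Cut off its generating function in the outer half of the margin. This gives a map $g$ equal to $f$ near the boundary of the small cube and to $F$ outside that half-margin. Doing this in every small cube that meets $\Lambda'$, we get
$$
d_{C^1}(g,f)=O(\rho^\theta\gamma^{-2})=o(1),\qquad d_{C^0}(g,f)=O(\rho^{2+\theta}\gamma^{-1})=o(\gamma\rho^2).
$$
The continuation of $\Lambda'$ moves by $O(d_{C^0}(g,f))$, so it stays where $g$ is affine. It is diagonal in the charts $u_Q^{-1}$.
\end{proof}

\begin{lemma}\label{l.flat}
Let $\Lambda$ be a diagonal horseshoe of $g$ given by Lemma \ref{l.lin}, with entropy $h$, and let $\eta>0$. There are an arbitrarily $C^1$-small perturbation $f'$ of $g$, supported arbitrarily near $\Lambda$, an integer $n$ and a hyperbolic diagonal matrix $A$ with the following property. For every large multiple $N$ of $n$ there is a compact set $K_0\subset O$, lying in one chart, such that:
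\begin{enumerate}
\item The sets $f'^i(K_0)$, $0\le i<N$, are disjoint, and their union $K$ is a basic set near $\Lambda$. The map $f'^N|K_0$ is conjugate to the full shift on an alphabet $\cW$, which may have only one letter.
\item Let $K_{w,i}$ be the $i$-th image of the cylinder of $w\in\cW$. Near $K_{w,i}$ the map $f'$ is given by one diagonal affine map. The coordinate $c$ is constant on each $K_{w,i}$ and on $K_0$.
\item The linear part of $f'^N$ on $K_0$ is $A^{N/n}$. In the notation of Proposition \ref{p.main}(b),
$$
\tfrac1N\log\#\cW+\lambda^c>h-\eta,\qquad\lambda^u+\lambda^c>h-\eta .
$$
\item $P(f'|K,\varphi)=P(f'|K,\varphi,r_0)$ for every continuous $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Code $\Lambda$ by a subshift of finite type whose symbols determine the pieces. Use as a marker a long word that cannot overlap itself and whose cylinder lies in $O$. For arbitrarily large $n$, the loops of length $n$ between consecutive markers give a compact set $\Lambda_0\subset O$ in one chart. Its first $n$ iterates are disjoint, and $g^n|\Lambda_0$ is a full shift on an alphabet $\cA$ with $\#\cA>e^{n(h-\eta/2)}$.

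The diagonal products along the loops take only polynomially many values in $n$. So we may assume that they all coincide. Let the center part of this product be $\diag(\beta_j,\beta_j^{-1})_{1\le j\le k}$, where the $|\beta_j|$ are exponentially large in $n$.

On every piece, compose $g$ with the same center map $\diag(e^{t_j},e^{-t_j})$, cutting off its Hamiltonian outside a fixed neighborhood of $\Lambda$. With suitable $t_j=O(1/n)$, the new multipliers satisfy $\beta_j+\beta_j^{-1}\in\Z$. For large $n$ the perturbation is small and the continuation of $\Lambda$ stays in the affine region. Let $A$ be the new return matrix and $B$ its center part.

Each block $\diag(\beta_j,\beta_j^{-1})$ is conjugate to an element of $SL(2,\Z)$. So $B$ preserves a lattice in $\R^{2k}$, and hence preserves arbitrarily fine lattices. On the cylinder of $a\in\cA$, the return map acts on the center by $c\mapsto Bc+b_a$. Compose with a tiny center translation at the last step of each loop. We may then assume that all $b_a$ belong to one $B$-invariant lattice $\Gamma$. Call the resulting map $f'$. Ruelle's inequality on the continuation of $\Lambda_0$ gives $\lambda^u+\lambda^c\ge\frac1n\log\#\cA$.

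Fix $a_0\in\cA$. Consider the $(\#\cA-1)^{T-1}$ words $w$ of length $T$ in which $a_0$ occurs at the first position and nowhere else. The center coordinate $c_w$ of the corresponding periodic point lies in a bounded set independent of $T$, and it satisfies
$$
(\Id-B^T)\,c_w\in\Gamma .
$$
The lattice $(\Id-B^T)^{-1}\Gamma$ contains $\Gamma$ with index
$$
|\det(\Id-B^T)|\le4^k\prod_j|\beta_j|^T=4^ke^{nT\lambda^c}.
$$
Each coset of $\Gamma$ has a bounded number of points in the bounded set. Therefore some value $c_*$ equals $c_w$ for a nonempty family $\cW$ of words with
$$
\#\cW\ge \mathrm{const}\cdot(\#\cA-1)^{T-1}e^{-nT\lambda^c},
$$
where the positive constant does not depend on $T$.

Put $N=nT$, and let $K_0$ consist of the points coded by concatenations of words of $\cW$. The center coordinates along an orbit form the unique bounded solution of a hyperbolic affine recursion. Every word of $\cW$ fixes $c_*$, so $c=c_*$ on $K_0$. This proves (1)--(3) for large $T$.

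It remains to prove (4). If $k=d$, then $K$ is a periodic orbit and there is nothing to prove. Otherwise, for $W\in\cW^l$, let $x_W\in K_0$ have itinerary $W$ at positions $0,\dots,l-1$ and a fixed letter elsewhere. Any two of these points have the same past itinerary and the same center coordinates. At negative times they therefore differ only in the strong unstable coordinates, so they lie in one strong unstable leaf.

Hence they are more than $2r_0$ apart at some time. By uniform continuity of the coding, this time lies in $[-l_0,Nl+l_0]$, with $l_0$ independent of $l$. Thus
$$
P(f'|K,\varphi,r_0)\ge\lim_{l\to\infty}\frac1{Nl}\log\sum_{W\in\cW^l}e^{\varphi_{Nl}(x_W)}=P(f'|K,\varphi).\qedhere
$$
\end{proof}

\section{Snakes over a flat set and proof of Proposition \ref{p.main}}

\subsection{Perturbing the center dynamics}
Let $K$ be as in Lemma \ref{l.flat}. Translate the center coordinate so that it vanishes on each $K_{w,i}$. The form $\omega$ is uniformly nondegenerate on $E^c$. So, after a linear symplectic change of $c$ in each chart, the Euclidean norm on $\R^{2k}$ is $C_1$-equivalent to the Riemannian norm, where $C_1$ depends only on $\cU$. Near $K_{w,i}$ we then have
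$$
f'(\xi,c)=(F_{w,i}(\xi),A_{w,i}\,c).
$$
Let $K_{v,w,i}$ be the part of $K_{w,i}$ whose preceding letter is $v$. These compact sets are pairwise disjoint.

Call a smooth Hamiltonian on $\R^{2k}$ \emph{$s$-small} if it vanishes to first order at $0$ and its Hessian is everywhere bounded by $s\le1$.

\begin{lemma}\label{l.real}
There is $C_2$, depending only on $\cU$, with the following property. Assign to each $K_{v,w,i}$ an $s_{v,w,i}$-small Hamiltonian, with time-one map $\phi_{v,w,i}$. Fix $R>0$ and sufficiently small disjoint neighborhoods of these sets. Then there are symplectic maps $\psi_\ell$, supported in these neighborhoods, such that as $\ell\to0$:
\begin{itemize}
\item $\psi_\ell\to\Id$ in the $C^0$ topology;
\item $d_x(f'\circ\psi_\ell,f')\le C_2\,s_{v,w,i}+o(1)$ on the neighborhood of $K_{v,w,i}$;
\item $\psi_\ell(\xi,\ell c)=(\xi,\ell\,\phi_{v,w,i}(c))$ whenever $|c|\le R$ and $(\xi,0)$ is near $K_{v,w,i}$.
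\end{itemize}
\end{lemma}

\begin{proof}
Cut off the Hamiltonian between the radii $3R$ and $6R$, and call the result $H$. Its Hessian is $O(s_{v,w,i})$, independently of $R$, and its time-one map is unchanged on the ball of radius $R$. Let $\zeta$ be a bump function supported in the given neighborhood and equal to $1$ near $K_{v,w,i}$.

Let $\psi_\ell$ be the time-one map of $\zeta(\xi,c)\,\ell^2H(c/\ell)$. The $cc$-block of the Hessian of this function is $O(s_{v,w,i})+O(\ell)$, and its other blocks are $O(\ell)$. The estimate follows because the angle between $E^c$ and $E^s\oplus E^u$ is uniformly bounded below.
\end{proof}

\subsection{The snake}
For $\sigma=(\sigma_1,\dots,\sigma_k)$, define maps of $\R^{2k}$ on each conjugate pair of coordinates by
$$
D_\sigma(x_j,y_j)=(\sigma_jx_j,\ y_j/\sigma_j),\qquad \Theta_\sigma(x_j,y_j)=\big(3\sigma_j^{-1}\sin(\sigma_jx_j)-y_j,\ x_j\big).
$$
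The orbits of $D_\sigma\Theta_\sigma$ are the solutions of $x_j^{t+1}+x_j^{t-1}=3\sin(\sigma_jx_j^t)$.

For large $\sigma_j$, there are at least $\sigma_j/2$ disjoint intervals in $[-1,1]$ that $3\sin(\sigma_jx)$ maps monotonically onto $[-2,2]$. On them its derivative has modulus at least $\sqrt5\,\sigma_j$. By the contraction principle, each bi-infinite sequence of these intervals contains exactly one solution. The linearized equation is diagonally dominant, so these solutions form a hyperbolic set. Hence $D_\sigma\Theta_\sigma$ has a horseshoe conjugate to a full shift on at least $\prod_j(\sigma_j/2)$ symbols.

The map $\Theta_\sigma$ is a shear followed by a rotation. The shear has Hamiltonian $\pm\sum_j 3\sigma_j^{-2}(\cos(\sigma_jx_j)-1)$, whose Hessian is bounded by $3$. Use the polar decomposition for linear maps, and subdivide all the flows. We obtain the following fact.

\medskip
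\noindent$(*)$ \emph{For every $s>0$ there is $m$ such that, for all $\sigma$ and all symplectic matrices $R_1,R_2$ of norm at most $e$, the map $R_1\Theta_\sigma R_2$ is a composition of $m$ time-one maps of $s$-small Hamiltonians.}

\subsection{Proof of Proposition \ref{p.main}}
Put $s=\delta/(2C_2)$ and $\kappa=k/(2C_2)$. Let $\eta'>0$ be much smaller than $\eta$.

\smallskip
\emph{Choice of the flat set.} Let $\pi$ be the period of the point $q$ of $f$. The powers of $Df^\pi|E^c(q)$ are bounded by some $C_0$, since its eigenvalues are simple and of modulus one. Let $C_3=2C_0C_1^2$, and choose $m$ by $(*)$ for the bound $\eta/(2C_2C_3^2)$. Choose a neighborhood $O$ of $q$ such that
\begin{equation}\label{e.q}
\|D\tilde f^{j\pi}|E^c(z)\|\le2C_0\qquad(z\in O,\ 1\le j\le m)
\end{equation}
for all $\tilde f$ close to $f$.

Choose a compact neighborhood $Z'$ of $Z$ with $\mu(Z')<\mu(Z)+\eta'$. Shrink $\cN$ so that $\nu(Z')<\mu(Z)+\eta'$ for all $\nu\in\cN$.

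Take a horseshoe from Proposition \ref{p.horse}. Replace $f$ by a nearby smooth map \cite{Z}, and apply Lemmas \ref{l.lin} and \ref{l.flat}, all with error $\eta'$. We take the charts so small that any chart meeting $Z$ lies in $Z'$. We obtain $f'$ and, for every large multiple $N$ of $n$, a set $K$ with $\cM(K)\subset\cN$ that satisfies (a), (b) and
\begin{equation}\label{e.W}
\tfrac1N\log\#\cW+\lambda^c>h_\mu(f)-4\eta'.
\end{equation}
For finitely many distinct measures, choose disjoint sets $\cN$. The horseshoes are then disjoint, since a nonempty intersection would carry an invariant measure. One smooth approximation serves for all of them, and the subsequent perturbations are local. This gives the last assertion of the proposition. It remains to prove (c) when $N$ is large.

\smallskip
\emph{Increasing the center expansion.} Let $L_{w,i}\subset\R^{2k}$ be the Lagrangian subspace spanned by the expanding center directions at $K_{w,i}$. These subspaces are invariant under the maps $A_{w,i}$.

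Whenever $i>m\pi$ and $K_{w,i}\cap Z=\emptyset$, assign to the sets $K_{v,w,i}$ the linear map that multiplies $L_{w,i}$ by $e^s$ and its orthogonal complement by $e^{-s}$. It is generated by an $s$-small Hamiltonian. The periodic measure with itinerary $w^\infty$ lies in $\cN$. So, for large $N$, there are at least $N(1-\mu(Z)-2\eta')$ such times for each $w$.

Let $\hat A_w$ be the resulting center product along $w$. Its Jacobian on $L_{w,0}$ is at least
$$
\exp\big(N\lambda^c+ksN(1-\mu(Z)-2\eta')\big).
$$
Its least expansion on $L_{w,0}$ tends to infinity with $N$, by Lemma \ref{l.flat}(3). The symplectic singular value decomposition gives
$$
\hat A_w=R_w\,D_{\sigma(w)}\,R_w',
$$
where $R_w,R_w'$ are symplectic of norm at most $e$, and the numbers $\log\sigma_j(w)$ are integers of size $O(N)$. There are $O(N^k)$ possible values of $\sigma(w)$. So $\sigma(w)$ equals a fixed $\sigma$ on a subset $\cW'\subset\cW$ of proportion at least $\mathrm{const}\cdot N^{-k}$. All the $\sigma_j$ are large, and
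\begin{equation}\label{e.sigma}
\sum_j\log\sigma_j\ge N\lambda^c+ksN(1-\mu(Z)-2\eta')-k .
\end{equation}

\smallskip
\emph{Inserting the snake.} Since $K_0\subset O$, \eqref{e.q} shows that the center products from time $0$ to the times $\pi,2\pi,\dots,m\pi$ have norm at most $C_3$. So do their inverses, because they are symplectic. Inserting a map at one of these times has the same effect as inserting its conjugate by the corresponding product at time $0$.

For $v,w\in\cW'$, use $(*)$ to write $(R'_w)^{-1}\Theta_\sigma R_v^{-1}$ as a composition of $m$ maps. Assign the appropriate conjugate of the $j$-th factor to $K_{v,w,j\pi}$. Its Hamiltonian is $\eta/(2C_2)$-small. Assign the zero Hamiltonian to all remaining sets. The center map along $w$, when the preceding letter is $v$, becomes
$$
\hat A_w\,(R_w')^{-1}\Theta_\sigma R_v^{-1}=R_w\,(D_\sigma\Theta_\sigma)\,R_v^{-1}.
$$
In the coordinate $R_v^{-1}c$, it is therefore the single map $D_\sigma\Theta_\sigma$, for all $v,w\in\cW'$.

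\smallskip
\emph{Conclusion.} Apply Lemma \ref{l.real}, with $R$ larger than all the intermediate center positions of orbits of the horseshoe of $D_\sigma\Theta_\sigma$. Take the supports inside $V$, and take those of the expanding perturbations disjoint from $Z$. For small $\ell$, the map $g=f'\circ\psi_\ell$ satisfies the distance bounds in (c).

Near $K$, the coordinate $\xi$ evolves as it does under $f'$. The coordinate $c/\ell$ evolves by the maps just constructed. Hence $g$ has an invariant set $\Lambda_g$, within $O(\ell)$ of $K$, whose $N$-th return map is conjugate to the product of the full shift on $\cW'$ and the horseshoe of $D_\sigma\Theta_\sigma$. The derivative on $\Lambda_g$ is block diagonal and both blocks are hyperbolic. So $\Lambda_g$ is a horseshoe. For small $\ell$, it lies in $V$ and $\cM(\Lambda_g)\subset\cN$.

Finally, $ks=\kappa\delta$. By \eqref{e.W} and \eqref{e.sigma},
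\begin{align*}
h_{top}(g|\Lambda_g)&\ge\frac1N\Big(\log\#\cW'+\sum_j\log\frac{\sigma_j}2\Big)\\
&\ge h_\mu(f)-4\eta'+\kappa\delta\,(1-\mu(Z)-2\eta')-O\Big(\frac{\log N}N\Big).
\end{align*}
The implied constant does not depend on $N$ or $V$. Taking $\eta'$ small and then $N$ large proves (c). \qed

\end{document}
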